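\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[hmargin=2.5cm,vmargin=3cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{claim}{Claim}[theorem]
\newcommand{\smallqed}{\hfill{\tiny $(\Box)$}\medskip}
\newcommand{\claimproof}{\noindent\emph{Proof of claim.} }
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{Packing $T$-joins and edge-colouring $r$-graphs\\ by reduction to nowhere-zero $4$-flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Seymour conjectured that every $r$-graph with no Petersen minor is $r$-edge-colourable. We reduce this question for all $r$, and the more general question of packing $T$-joins, to nowhere-zero $4$-flows. Suppose that all $T$-cuts of a graph have the same parity and that the smallest has $d$ edges. We prove that there are $d$ disjoint $T$-joins, unless the graph has a bridgeless minor with no nowhere-zero $4$-flow, or a minor of minimum degree at least~$4$ and girth at least~$5$. The proof uses no embedding and no discharging. Together with known results on $4$-flows, it establishes Seymour's conjecture, for every $r$, on the projective plane and on the torus, for apex graphs, for doublecross graphs, and for graphs that exclude the Petersen graph minus an edge as a minor. The planar case is included, so the projective hypercube of dimension $2k$ bounds the planar graphs of odd-girth at least $2k+1$.
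\end{abstract}

\section{Introduction}

Graphs are finite and simple. Multigraphs may have parallel edges but no loops. A multigraph has a given graph as a minor, or has a given kind of drawing, if its underlying graph does. We write $\delta(S)$ for the set of edges with exactly one end in the vertex set $S$. An \emph{$r$-graph} is an $r$-regular multigraph in which $|\delta(S)|\geq r$ whenever $|S|$ is odd. Every $r$-regular multigraph with a proper $r$-edge-colouring is an $r$-graph. The Petersen graph shows that the converse fails.

\paragraph{Homomorphism bounds and edge-colourings}
A graph $B$ \emph{bounds} a class if each member of the class has a homomorphism to $B$. The \emph{projective hypercube} $PC(2k)$ is the Cayley graph on $\mathbb Z_2^{2k}$ generated by the standard basis and the all-$1$ vector. Beaudou, Foucaud and Naserasr~\cite{BFN} proved that $PC(2k)$ bounds the $K_4$-minor-free graphs of odd-girth at least $2k+1$, and they deduced edge-colouring results for $K_4$-minor-free $(2k+1)$-graphs. Their motivation was the following pair of extensions of the Four-Colour Theorem.

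\begin{conjecture}[Naserasr \cite{N07}]\label{conj:PC}
Every planar graph of odd-girth at least $2k+1$ has a homomorphism to $PC(2k)$.
\end{conjecture}

\begin{conjecture}[Seymour \cite{S79}]\label{conj:planar}
For every $r$, planar $r$-graphs are $r$-edge-colourable.
\end{conjecture}

The two statements are equivalent when $r=2k+1$~\cite{N07}. The literature covers Conjecture~\ref{conj:planar} for $r\leq 8$~\cite{Gu,DKK,CEKS,CES}; see~\cite{Lee} for a recent account.

\paragraph{Excluding the Petersen graph}
Planarity is not believed to be the real reason for Conjecture~\ref{conj:planar}.

\begin{conjecture}[Seymour, see \cite{DKK,KSY}]\label{conj:petersen}
For every $r$, the $r$-graphs with no Petersen minor are $r$-edge-colourable.
\end{conjecture}

The case $r=3$ is the cubic case of Tutte's $4$-flow conjecture~\cite{T66}, which predicts a nowhere-zero $4$-flow in every bridgeless graph with no Petersen minor. Robertson, Seymour and Thomas~\cite{RST} reduced the cubic case to two families. A graph is \emph{apex} if it becomes planar when some vertex is deleted. It is \emph{doublecross} if it can be drawn in the plane with at most two crossings, all on the boundary of the outer region. Cubic doublecross graphs were settled in~\cite{ESST}, and cubic apex graphs only recently in~\cite{Iapex}.

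Much less is known for $r\geq 4$. Kidner, Steffen and Yu~\cite{KSY} proved Conjecture~\ref{conj:petersen} on the projective plane for $r=4$ and $r=5$. For graphs with no $K_5$-minor, with no $K_{3,3}$-minor, or with one crossing, the question is equivalent to the planar one~\cite{MSWZ}.

\paragraph{Packing $T$-joins}
Let $T$ be a set of vertices of a multigraph $G$. A \emph{$T$-join} is a set of edges in which the vertices of odd degree are exactly those of $T$. A \emph{$T$-cut} is a set $\delta(S)$ with $|S\cap T|$ odd.

\begin{definition}
For $d\geq 1$, the pair $(G,T)$ is a \emph{$d$-graft} if every vertex of $T$ has degree congruent to $d$ modulo~$2$, every other vertex has even degree, and every $T$-cut has at least $d$ edges. It \emph{packs} if $E(G)$ can be partitioned into $d$ $T$-joins.
\end{definition}

If $G$ is an $r$-graph, then $(G,V(G))$ is an $r$-graft. It packs exactly when $G$ is $r$-edge-colourable, because $r$ odd degrees with sum $r$ are all equal to~$1$.

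\paragraph{Our results}
Our main theorem holds for arbitrary multigraphs.

\begin{theorem}\label{thm:main}
If a $d$-graft $(G,T)$ does not pack, then some graph $H$ that is a minor of $G$ satisfies one of the following.
\begin{enumerate}[(i)]
\item $H$ is bridgeless and has no nowhere-zero $4$-flow.
\item $H$ has minimum degree at least $4$ and girth at least $5$.
\end{enumerate}
\end{theorem}

Outcome (i) cannot be dropped, since such a graph $H$ and its vertices of odd degree form a $3$-graft that does not pack. Outcome (ii) is excluded by simple counting in many classes. In those classes the problem for all $d$ therefore reduces to the case $d=3$. Let $P^-$ be the Petersen graph with one edge deleted.

\begin{theorem}\label{thm:classes}
For every $r\geq 1$, an $r$-graph $G$ is $r$-edge-colourable in each of the following cases.
\begin{enumerate}[(a)]
\item $G$ has no $P^-$-minor.
\item $G$ has no Petersen minor and embeds in the projective plane or in the torus.
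\item $G$ is doublecross.
\item $G$ is apex.
\end{enumerate}
Moreover, every $d$-graft whose multigraph satisfies (a), (b) or (c) packs.
\end{theorem}

The proof of Theorem~\ref{thm:main} is self-contained. Theorem~\ref{thm:classes} also uses the results quoted in Theorem~\ref{thm:flows} below, which rest on the Four-Colour Theorem or on other computer-assisted proofs. It does not use the known cases $4\leq r\leq 8$ of Conjecture~\ref{conj:planar}. We do not prove Conjecture~\ref{conj:petersen} in full; Section~\ref{sec:remarks} says what is missing.

Our starting point comes from earlier work. One packs a slightly modified graph, and notes that each member of the packing must be blocked by a cut, its \emph{mate}. Mates appear in the work of Geelen and Guenin~\cite{GG} on odd circuits. They are used in~\cite{Gu,DKK,CEKS,CES}, where they are excluded by local arguments in the plane. The new step is Lemma~\ref{lem:key}. It shows that, in any graph, four exchangeable colours cannot keep their mates under all Kempe changes.

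Section~\ref{sec:prelim} collects the tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main} and Theorem~\ref{thm:classes} in Section~\ref{sec:families}. Section~\ref{sec:applis} returns to planar graphs and the questions of~\cite{BFN}.

\section{Preliminaries}\label{sec:prelim}

\subsection{General definitions and observations}

If $J$ is a $U$-join and $S$ is a set of vertices, then
\begin{equation}\label{eq:parity}
|J\cap\delta(S)|\equiv|S\cap U| \pmod 2.
\end{equation}
Thus every $T$-join meets every $T$-cut. In a $d$-graft every $T$-cut has size congruent to $d$ modulo~$2$, and every component contains an even number of vertices of $T$. For every set $J$ of edges we have the submodular inequality
\begin{equation}\label{eq:submod}
|J\cap\delta(S\cap S')|+|J\cap\delta(S\cup S')|\leq|J\cap\delta(S)|+|J\cap\delta(S')|.
\end{equation}

To \emph{contract} a set $S$ in a $d$-graft, we identify its vertices, delete the loops, and put the new vertex in $T$ if and only if $|S\cap T|$ is odd. The result is a $d$-graft.

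\begin{lemma}\label{lem:heavy}
Suppose that two vertices $a,b$ of a $d$-graft $(G,T)$ are joined by $m\geq d$ edges. If the graft obtained by contracting $\{a,b\}$ packs, then so does $(G,T)$.
\end{lemma}
\begin{proof}
Regarded in $G$, each class of the packing is a $T$-join or a $(T\sd\{a,b\})$-join. Let $s\leq d$ be the number of classes of the second kind. The parity of the degree of $a$ gives $s\equiv m\pmod 2$. Add one $ab$-edge to each of these $s$ classes, and add the remaining $m-s$ edges to any one class.
\end{proof}

\begin{definition}
For $d\geq2$, a $T$-join $J$ of a $d$-graft $(G,T)$ is \emph{removable} if $(G-J,T)$ is a $(d-1)$-graft.
\end{definition}

The degree conditions hold automatically in $G-J$. By parity, a $T$-join $J$ that is not removable leaves at most $d-3$ edges in some $T$-cut. Every class of a packing is removable.

\subsection{Nowhere-zero $4$-flows}

We regard a \emph{nowhere-zero $4$-flow} as an assignment of nonzero elements of $\mathbb Z_2^2$ to the edges, with sum zero at each vertex. On a cubic graph this is a proper $3$-edge-colouring. Contracting edges preserves such a flow. Conversely, a flow extends when a class of two or more parallel edges is uncontracted, because for $m\geq 2$ every element of $\mathbb Z_2^2$ is a sum of $m$ nonzero elements.

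\begin{lemma}\label{lem:small}
Every $1$-graft and every $2$-graft packs. If $(G,T)$ is a $3$-graft, then $G$ is bridgeless, and $(G,T)$ packs if and only if $G$ has a nowhere-zero $4$-flow.
\end{lemma}
\begin{proof}
For $d=1$, the set $E(G)$ is a $T$-join. For $d=2$, a $T$-join exists because each component meets $T$ evenly, and its complement is a $T$-join because all degrees are even. For $d=3$, the set $T$ consists of the vertices of odd degree, so a bridge would be a $T$-cut of size~$1$. An assignment of the three nonzero values is a flow exactly when, at each vertex, they all occur with the same parity. That parity is the parity of the degree, so the condition says that each value forms a $T$-join.
\end{proof}

We use the following known results.

\begin{theorem}\label{thm:flows}\leavevmode
\begin{enumerate}[(a)]
\item \emph{(Thomas and Thomson~\cite{TT}.)} Every bridgeless graph with no $P^-$-minor has a nowhere-zero $4$-flow.
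\item \emph{(Inoue et al.~\cite{Iproj,Itorus}.)} Every bridgeless graph that has no Petersen minor and embeds in the projective plane or in the torus has a nowhere-zero $4$-flow.
\item \emph{(Edwards et al.~\cite{ESST}; Inoue et al.~\cite{Iapex}.)} Every $2$-connected cubic graph that is doublecross or apex is $3$-edge-colourable.
\end{enumerate}
\end{theorem}

The papers cited in (b) prove more. They describe all the exceptions on these two surfaces, and each exception has a Petersen minor.

A $3$-connected graph with at least five vertices is \emph{quasi $4$-connected} if, for every partition $(A,B,C)$ of its vertices with $|C|=3$ and no edge between $A$ and $B$, one of $A$ and $B$ has at most one vertex.

\begin{theorem}[Thomas and Thomson \cite{TT}]\label{thm:TT}
Every quasi $4$-connected nonplanar graph of girth at least~$5$ has a $P^-$-minor.
\end{theorem}

\section{A sufficient condition for packing $T$-joins}\label{sec:main}

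\subsection{Finding a removable $T$-join}

Let $Z$ be a cycle of length $2$, $3$ or $4$ in a multigraph $G$. We write it as
\[
Z=\{e,f\}\cup D,\qquad e=ab,\quad f=a'b',\quad \{a,a'\}\cap\{b,b'\}=\emptyset,
\]
where $D$ consists of an edge $aa'$ if $a\neq a'$ and an edge $bb'$ if $b\neq b'$. So $|D|$ is $0$, $1$ or $2$. Let $G^Z$ be obtained from $G$ by deleting $D$ and adding a parallel copy $e^+$ of $e$ and a parallel copy $f^+$ of $f$.

\begin{lemma}\label{lem:key}
Let $(G,T)$ be a $d$-graft with $d\geq 4$, and let $Z$ be as above. If $E(G^Z)$ can be partitioned into $d$ $T$-joins, then $(G,T)$ has a removable $T$-join.
\end{lemma}
\begin{proof}
Let $J_1,\ldots,J_d$ be such a partition, and suppose that $(G,T)$ has no removable $T$-join. In particular, $(G,T)$ does not pack.

If some class contains both $e^+$ and $f^+$, then replacing these two edges by $D$ gives a packing of $G$. If some class contains both $e$ and $e^+$, then we delete them from it and replace $f^+$, in its class, by the path $D\cup\{e\}$. This also gives a packing of $G$. By symmetry, the four edges $e,e^+,f,f^+$ lie in distinct classes, say $J_1,J_2,J_3,J_4$ in this order. Put
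\[
F=(J_1\cup J_2\cup J_3\cup J_4)\setminus\{e,e^+,f,f^+\}.
\]
Then $E(G)$ is the disjoint union of $Z,F,J_5,\ldots,J_d$. We will recolour $F$ and leave $J_5,\ldots,J_d$ fixed.

Let $(x_1,x_2,x_3,x_4)=(a,a,a',a')$. A \emph{colouring} is a map $c:F\to\{1,2,3,4\}$ for which there is a rearrangement $(y_1,y_2,y_3,y_4)$ of $(b,b,b',b')$ such that each $c^{-1}(k)$ is a $(T\sd\{x_k,y_k\})$-join. Colour $k$ is \emph{aligned} in $c$ if $(x_k,y_k)$ is $(a,b)$ or $(a',b')$. The classes $J_1,\ldots,J_4$ define a colouring $c_0$ in which all four colours are aligned.

A set of vertices is \emph{separating} if it contains $a$ and $a'$ and contains neither $b$ nor $b'$. Let $\cL$ be the family of separating sets $S$ such that $|S\cap T|$ is odd and $|J_i\cap\delta(S)|=1$ for every $i\geq 5$. This family does not depend on the colouring.

\begin{claim}\label{clm:basic}
Let $c$ be a colouring.
\begin{enumerate}[(1)]
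\item If $S\in\cL$, then $\delta(S)$ contains an edge of $F$.
\item If $S,S'\in\cL$ and some colour is absent from $\delta(S\cup S')$ or from $\delta(S\cap S')$, then $S\cup S'$ and $S\cap S'$ both belong to $\cL$.
\item Suppose that $R\in\cL$ and that the colours $k$ and $l$ are absent from $\delta(R)$. Exchanging $k$ and $l$ on all edges with both ends outside $R$ gives a colouring, in which $y_k$ and $y_l$ are exchanged.
\end{enumerate}
\end{claim}
\claimproof
(1) Outside $F$, the $T$-cut $\delta(S)$ of $G$ contains only $e$, $f$ and $d-4$ further edges.

(2) Both sets are separating. By~\eqref{eq:parity}, a separating set whose cut misses a colour meets $T$ oddly. So one of the two sets meets $T$ oddly. So does the other, because $S$ and $S'$ do. Each $J_i$ with $i\geq5$ therefore meets both cuts, and by~\eqref{eq:submod} it meets each of them exactly once.

(3) The degrees in colours $k$ and $l$ are unchanged at the vertices of $R$ and are exchanged at all other vertices. The set $R$ contains $x_k$ and $x_l$, and contains neither $y_k$ nor $y_l$.
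\smallqed

We call the operation in (3) \emph{swapping $\{k,l\}$ outside $R$}. The next claim produces the mates.

\begin{claim}\label{clm:mate}
If $k$ is aligned in a colouring $c$, then there is a set $S\in\cL$ such that every edge of $F\cap\delta(S)$ has colour $k$.
\end{claim}
\claimproof
By symmetry assume that $(x_k,y_k)=(a,b)$. Then $J=c^{-1}(k)\cup\{e\}$ is a $T$-join of $G$. It is not removable, so some $T$-cut $\delta(S)$ satisfies $|\delta(S)\setminus J|\leq d-3$.

For the three colours $l\neq k$, the vertices $x_l$ are $a,a',a'$ and the vertices $y_l$ are $b,b',b'$, in some order. Let $m$ be the number of these colours for which $x_l$ and $y_l$ lie on different sides of the cut. The other $3-m$ of them appear on $\delta(S)$ by~\eqref{eq:parity}, and so do $J_5,\ldots,J_d$. Hence
\[
d-3\;\geq\;|\delta(S)\setminus J|\;\geq\;(d-4)+(3-m)+|\delta(S)\cap(D\cup\{f\})|,
\]
that is,
\begin{equation}\label{eq:m}
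m\geq|\delta(S)\cap(D\cup\{f\})|+2.
\end{equation}

Suppose that $f\notin\delta(S)$. A colour counted by $m$ then has $x_l=a$ with $aa'\in\delta(S)\cap D$, or has $y_l=b$ with $bb'\in\delta(S)\cap D$. Each of these possibilities concerns only one colour. So $m\leq|\delta(S)\cap D|$, contradicting~\eqref{eq:m}.

Thus $f\in\delta(S)$. Since $m\leq3$, inequality~\eqref{eq:m} gives $\delta(S)\cap D=\emptyset$. After complementing $S$ if necessary, $S$ is separating. The set $\delta(S)\setminus J$ contains $f$ and an edge of each of $J_5,\ldots,J_d$. These are already $d-3$ edges, so it contains nothing else.
\smallqed

For a pair $P$ of colours and a set $X$ of vertices, consider the members of $\cL$ that contain $X$ and whose cut has no edge with a colour from $P$ in $c_0$. By Claim~\ref{clm:basic}(2), these sets are closed under intersection. If there is any such set, let $R_P(X)$ be the smallest one.

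We alternate between two partitions of the colours into pairs:
\[
\pi_t=\bigl\{\{1,3\},\{2,4\}\bigr\}\ \text{ for even } t,\qquad
\pi_t=\bigl\{\{1,2\},\{3,4\}\bigr\}\ \text{ for odd } t.
\]
Two colours that form a pair of $\pi_t$ lie in different pairs of $\pi_{t-1}$. Define
\[
X_0=\{a,a'\},\qquad X_{t+1}=R_P(X_t)\cup R_Q(X_t)\quad\text{where }\pi_t=\{P,Q\}.
\]
The next claim shows that these sets exist. A colouring is \emph{fixed at $X$} if it agrees with $c_0$ on every edge of $F$ that has an end in $X$.

\begin{claim}\label{clm:induction}
For every $t\geq0$, the set $R_P(X_t)$ exists for both pairs $P\in\pi_t$. Moreover, let $c$ be a colouring fixed at $X_{t+1}$, let $k$ be a colour, and let $P$ be the pair of $\pi_t$ that does not contain $k$. Then there is a set $S\in\cL$ containing $R_P(X_t)$ such that every edge of $F\cap\delta(S)$ with an end outside $X_{t+1}$ has colour $k$ in $c$.
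\end{claim}
\claimproof
We use induction on $t$. Let $\pi_t=\{P,Q\}$ with $Q=\{k,l\}$. We first prove an auxiliary statement.

\begin{itemize}
\item[$(*)$] Suppose that either $c=c'=c_0$, or $c$ is a colouring fixed at $X_t$ and $c'$ is obtained from $c$ by swapping $Q$ outside a member of $\cL$ that contains $X_t$. Then there is a set $S\in\cL$ containing $X_t$ such that every edge of $F\cap\delta(S)$ has colour $k$ in $c$ or colour $l$ in $c'$.
\end{itemize}

Let $t=0$. By Claim~\ref{clm:mate}, it suffices to show that $k$ is aligned in $c$ or that $l$ is aligned in $c'$. This is clear if $c=c_0$. Otherwise, the vertex $y_k$ of $c$ is the vertex $y_l$ of $c'$; call it $y$. Since $Q$ is $\{1,3\}$ or $\{2,4\}$, one of $x_k,x_l$ is $a$ and the other is $a'$. The colour corresponding to $a$ is aligned if $y=b$, and the colour corresponding to $a'$ is aligned if $y=b'$.

Let $t\geq1$. Both $c$ and $c'$ are fixed at $X_t$. Apply the claim for $t-1$ to $c$ and $k$, obtaining a set $S_1$, and to $c'$ and $l$, obtaining a set $S_2$. The colours $k$ and $l$ lie in different pairs of $\pi_{t-1}$. Hence $S_1$ contains one of the two sets whose union is $X_t$, and $S_2$ contains the other. So $S=S_1\cup S_2$ contains $X_t$.

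An edge of $F\cap\delta(S)$ lies in $\delta(S_1)$ or in $\delta(S_2)$, and it has an end outside $X_t$. It therefore has colour $k$ in $c$ or colour $l$ in $c'$. In both cases its colour in $c$ belongs to $Q$. By Claim~\ref{clm:basic}(2), $S\in\cL$. This proves $(*)$.

Taking $c=c'=c_0$ in $(*)$ shows that $R_P(X_t)$ exists. By symmetry $R_Q(X_t)$ exists, so $X_{t+1}$ is defined.

Now let $c$ be fixed at $X_{t+1}$, and put $R=R_Q(X_t)$. As $R\subseteq X_{t+1}$, the colours of $Q$ are absent from $\delta(R)$ in $c$. Let $c'$ be obtained from $c$ by swapping $Q$ outside $R$, and let $S$ be given by $(*)$. Consider an edge that has colour $l$ in $c'$ and has an end outside $X_{t+1}$. It is not in $\delta(R)$, so both its ends are outside $R$, and it has colour $k$ in $c$. Thus the edges of $F\cap\delta(S)$ have the required colour.

It remains to show that $R_P(X_t)\subseteq S$. In $c$, the colours of $P$ are absent from $\delta(S)$ and from $\delta(R_P(X_t))$. They are therefore absent from $\delta(S')$, where $S'=S\cap R_P(X_t)$, and $S'\in\cL$ by Claim~\ref{clm:basic}(2). Since $S'\subseteq X_{t+1}$, they are also absent from $\delta(S')$ in $c_0$. As $X_t\subseteq S'$, the minimality of $R_P(X_t)$ gives $S'=R_P(X_t)$.
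\smallqed

The sets $X_t$ form an increasing sequence of subsets of $V(G)$, so $X_{t+1}=X_t$ for some $t$. Then $R_P(X_t)=R_Q(X_t)=X_t$, where $\pi_t=\{P,Q\}$. Hence $X_t\in\cL$, and all four colours are absent from $\delta(X_t)$. This contradicts Claim~\ref{clm:basic}(1).
\end{proof}

\subsection{Main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G_0$ be the multigraph of a graft that does not pack. Let $\mathcal G$ be the class of multigraphs whose underlying graph is a minor of $G_0$. This class is closed under deleting, contracting and duplicating edges. Choose $d$ minimum, and then $n$ minimum, such that some $d$-graft on $n$ vertices with multigraph in $\mathcal G$ does not pack. Call every such graft \emph{critical}, and let $(G,T)$ be one of them.

By Lemma~\ref{lem:small}, $d\geq3$. If $d=3$, then $G$ is bridgeless and has no nowhere-zero $4$-flow. Contracting classes of parallel edges, as long as there are any, preserves both properties and yields outcome (i).

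Suppose that $d\geq4$. By the minimality of $d$, no critical graft has a removable $T$-join. By the minimality of $n$, the multigraph $G$ is connected, and clearly $n\geq2$. We show in four steps that $G$ satisfies (ii).

\paragraph{Step 1} \emph{No critical graft has parallel edges.}
Suppose that two vertices $a,b$ of a critical graft are joined by at least two edges. Repeatedly add two more $ab$-edges. By Lemma~\ref{lem:heavy} and the minimality of $n$, the graft eventually packs. The last graft of this sequence that does not pack is critical. Lemma~\ref{lem:key}, applied to a cycle formed by two $ab$-edges, gives it a removable $T$-join, a contradiction.

\paragraph{Step 2} \emph{A $T$-cut of $G$ with at least two vertices on each side has at least $d+2$ edges.}
Otherwise, by parity, such a $T$-cut $\delta(S)$ has exactly $d$ edges. Each side induces a connected multigraph. Indeed, if a side were disconnected, one of its components would meet $T$ oddly and, since $G$ is connected, would define a smaller $T$-cut. Contracting either side thus gives a $d$-graft with multigraph in $\mathcal G$ and with fewer vertices. Both of these grafts pack, and in both packings each class contains exactly one edge of $\delta(S)$. Uniting the classes that share an edge gives a packing of $(G,T)$, a contradiction.

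\paragraph{Step 3} \emph{$G$ has no cycle of length $3$ or $4$.}
Let $Z=\{e,f\}\cup D$ be such a cycle. Degrees have the same parity in $G^Z$ as in $G$. A cut meets $Z$ in an even number of edges. So it can be smaller in $G^Z$ than in $G$ only if $|D|=2$ and it meets $Z$ exactly in $D$. In that case it loses two edges, and it has $a,b$ on one side and $a',b'$ on the other. By Step~2, $(G^Z,T)$ is a $d$-graft.

The multigraph $G^Z$ belongs to $\mathcal G$, has $n$ vertices and has parallel edges. By Step~1 the graft $(G^Z,T)$ packs. Lemma~\ref{lem:key} now gives a removable $T$-join of $(G,T)$, a contradiction.

\paragraph{Step 4} \emph{$G$ has minimum degree at least $4$.}
The vertices of $T$ have degree at least $d\geq4$. The other vertices have positive even degree. Suppose that $v\notin T$ has exactly two edges, $vx$ and $vy$. The graft obtained by contracting $\{v,x\}$ packs. Adding $vx$ to the class that contains $vy$ gives a packing of $(G,T)$, a contradiction.
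\end{proof}

\section{Families of edge-colourable $r$-graphs}\label{sec:families}

\subsection{Graphs of minimum degree four and girth five}

We first exclude outcome (ii) from the classes that concern us.

\begin{lemma}\label{lem:girth}
Let $H$ be a graph of minimum degree at least $4$ and girth at least $5$. Then $H$ embeds in no surface of Euler characteristic at least $-3$, is not apex, and has a $P^-$-minor.
\end{lemma}
\begin{proof}
We may assume that $H$ is connected. Let it have $n$ vertices and $m\geq 2n$ edges. Counting the vertices within distance~$2$ of one vertex gives $n\geq17$. If $H$ embeds in a surface of Euler characteristic $\chi$, then Euler's formula gives $\chi\leq n-\frac{3m}{5}\leq-\frac n5<-3$.

Suppose that $H-z$ is planar. Its vertices of degree~$3$ are neighbours of $z$. Their closed neighbourhoods in $H-z$ are pairwise disjoint, since otherwise $z$ would lie on a cycle of length at most~$4$. So they make up at most a quarter of $H-z$, and $H-z$ has average degree at least $\frac{15}{4}$. But a planar graph of girth at least~$5$ has average degree less than $\frac{10}{3}$.

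For the last assertion, choose a subgraph $K$ of $H$ with $p\geq6$ vertices and at least $2p-5$ edges, with $p$ minimum. A graph of girth at least~$5$ on six vertices has at most six edges, so $p\geq7$. By minimality, $K$ has minimum degree at least~$3$. It is nonplanar, because $2p-5>\frac53(p-2)$. By Theorem~\ref{thm:TT}, it remains to show that $K$ is quasi $4$-connected.

If it is not, then $V(K)$ has a partition $(A,B,C)$ with $A$ and $B$ nonempty and no edge between them, such that either $|C|\leq2$, or $|C|=3$ and $|A|,|B|\geq2$. If $A$ were independent, each of its vertices would have three neighbours in $C$. We would then have $|C|=3$ and $|A|\geq 2$, and hence a $4$-cycle. So $A$ contains an edge. The ends of this edge and their neighbours are at least six vertices of $A\cup C$. Similarly $|B\cup C|\geq6$. By the minimality of $p$,
\[
|E(K)|\leq(2|A\cup C|-6)+(2|B\cup C|-6)\leq2p-6,
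\]
a contradiction.
\end{proof}

\subsection{Excluded minors, surfaces and doublecross graphs}

In a drawn bridgeless multigraph, we \emph{expand} a vertex as follows. An isolated vertex is deleted. A vertex of degree~$2$ is replaced by a copy of $K_4$ minus an edge. A vertex of larger degree is replaced by a small cycle that meets its edges in their cyclic order. All new vertices have degree~$3$, and no bridge or crossing is created. A nowhere-zero $4$-flow of the expanded multigraph yields one of the original by contraction.

\begin{proof}[Proof of Theorem~\ref{thm:classes}(a)--(c)]
We show that $G$ has no minor as in Theorem~\ref{thm:main}. This also proves the statement about $d$-grafts. In cases (a) and (b) the hypothesis passes to minors. Outcome (i) is then excluded by Theorem~\ref{thm:flows}(a) and (b), and outcome (ii) by Lemma~\ref{lem:girth}.

Let $G$ be doublecross. Replacing each crossing by a crosscap shows that $G$ embeds in the Klein bottle, so Lemma~\ref{lem:girth} excludes (ii). Let $H$ be a bridgeless minor of $G$, obtained from a subgraph $G'$ of the underlying graph by contracting a set $C$ of edges. Every bridge of $G'$ lies in $C$. Delete these bridges and expand every vertex. Each component of the result is a $2$-connected cubic doublecross graph, and is $3$-edge-colourable by Theorem~\ref{thm:flows}(c). Hence $G'$ has a $\mathbb Z_2^2$-flow that vanishes only on its bridges. Contracting $C$ gives a nowhere-zero $4$-flow of $H$.
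\end{proof}

\subsection{Apex graphs}

Theorem~\ref{thm:flows}(c) only provides $4$-flows in apex graphs whose apex has degree~$3$. We therefore repeat the proof of Theorem~\ref{thm:main} while keeping control of that degree.

\begin{proof}[Proof of Theorem~\ref{thm:classes}(d)]
Call a $d$-graft $(G,T)$ \emph{rooted} if it has a specified vertex $z\in T$, of degree exactly $d$, such that $G-z$ is planar. It suffices to show that every rooted graft packs. Suppose not, and choose a counterexample with $d$ minimum, and then with the fewest vertices.

By Lemma~\ref{lem:small}, $d\geq3$. Suppose that $d=3$. Fix a plane drawing of $G-z$ and expand every vertex other than $z$, inserting the edges to $z$ anywhere in the cyclic orders. Each component of the result is a $2$-connected cubic apex graph. By Theorem~\ref{thm:flows}(c) and Lemma~\ref{lem:small}, the graft packs. Hence $d\geq4$.

A removable $T$-join has exactly one edge at $z$, so removing it leaves a rooted $(d-1)$-graft. No counterexample with this value of $d$ therefore has a removable $T$-join. Components that do not contain $z$ are planar and pack by part (a), so $G$ is connected. The four steps of the proof of Theorem~\ref{thm:main} now apply, as follows.
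\begin{enumerate}[1.]
\item Duplicating or contracting an edge of $G-z$ keeps the graft rooted. So in every counterexample with these minimum parameters, deleting the root leaves no parallel edges.
\item Let $\delta(S)$ be a $T$-cut of size $d$ with $z\notin S$. Contracting the connected set $S$ keeps $z$ as a root. Contracting the other side creates a new root of degree $d$, whose deletion leaves the planar multigraph $G[S]$. So Step~2 holds unchanged.
\item If $Z$ is a cycle of $G-z$, then $z$ has degree $d$ in $G^Z$ and $G^Z-z$ is planar. So $G-z$ has no cycle of length $3$ or $4$.
\item Let $v\notin T$ have degree~$2$. Its two edges do not both go to $z$, since $\delta(\{v,z\})$ would then be a $T$-cut of size $d-2$. We may therefore contract $v$ with a neighbour other than $z$, as in Step~4. So every vertex has degree at least~$4$.
\end{enumerate}

Let $G-z$ have $p$ vertices. Since $|T|$ is even, one of them belongs to $T$ and has degree at least $d$ in $G$. Hence
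\[
2|E(G-z)|\geq 4(p-1)+d-\deg(z)=4(p-1).
\]
On the other hand, $G-z$ is a planar graph with no cycle of length less than~$5$. It has at most $\max\{p-1,\frac53(p-2)\}$ edges, which is less than $2(p-1)$ when $p\geq2$. So $p=1$. Then $G$ consists of $d$ parallel edges and packs, a contradiction.
\end{proof}

\section{Applications to planar graphs}\label{sec:applis}

The graph $P^-$ is nonplanar, so Theorem~\ref{thm:classes}(a) contains Conjecture~\ref{conj:planar}. By the equivalence proved in~\cite{N07}, Conjecture~\ref{conj:PC} follows. Naserasr, Sen and Sun~\cite{NSS} showed that a graph of odd-girth at least $2k+1$ needs at least $2^{2k}$ vertices to bound the planar graphs of odd-girth at least $2k+1$. Together, these facts answer the planar case of the problem on smallest bounds posed in~\cite{BFN}.

\begin{corollary}
For every $k\geq1$, the graph $PC(2k)$ bounds the planar graphs of odd-girth at least $2k+1$. It has the smallest order among the bounds of odd-girth $2k+1$.
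\end{corollary}

A stronger conjecture of Seymour, also discussed in~\cite{BFN}, states that every planar multigraph $G$ satisfies $\chi'(G)=\lceil\chi'_f(G)\rceil$. Here $\chi'_f$ is the fractional chromatic index. It is at least the maximum degree, and at least $2|E(G[S])|/(|S|-1)$ for every set $S$ of odd size at least~$3$. The nonplanar parts of Theorem~\ref{thm:classes} give cases of this conjecture in which $G$ is not regular.

\begin{corollary}\label{cor:exact}
Let $G$ be a plane multigraph and let $d=\lceil\chi'_f(G)\rceil$. Then $\chi'(G)=d$ in each of the following cases.
\begin{enumerate}[(a)]
\item The vertices of degree less than $d$ all lie on the boundaries of two faces.
\item $|V(G)|$ is odd and $|E(G)|=d(|V(G)|-1)/2$.
\end{enumerate}
\end{corollary}
\begin{proof}
We may assume that $d\geq 1$. Form $G'$ by adding a vertex $z$ and joining it to each vertex $v$ by $d-\deg(v)$ edges. Let $T$ be whichever of $V(G)$ and $V(G)\cup\{z\}$ has even size. The degree of $z$ is $d|V(G)|-2|E(G)|$. For every $S\subseteq V(G)$ of odd size, the cut of $S$ in $G'$ has $d|S|-2|E(G[S])|\geq d$ edges. So $(G',T)$ is a $d$-graft. In a packing, each class has exactly one edge at each vertex of $G$, so a packing gives a proper $d$-edge-colouring of $G$.

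In case (a), adding a handle between the two faces embeds $G'$ in the torus. It has no Petersen minor, because it is apex and the Petersen graph is not. Theorem~\ref{thm:classes}(b) applies. In case (b), $z$ has degree $d$, so $G'$ is an apex $d$-graph and Theorem~\ref{thm:classes}(d) applies.
\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\begin{itemize}
\item[1.] We do not know whether outcome (ii) of Theorem~\ref{thm:main} is needed. Lemma~\ref{lem:girth} falls one edge short of answering the following question.

\begin{problem}\label{pb:girth}
Does every graph of minimum degree at least $4$ and girth at least $5$ have a Petersen minor?
\end{problem}

By Theorem~\ref{thm:main}, a positive answer would make Tutte's $4$-flow conjecture equivalent to the statement that every $d$-graft with no Petersen minor packs. That statement contains Conjecture~\ref{conj:petersen}.

\item[2.] Lemma~\ref{lem:girth} already gives this equivalence within the class of apex graphs, and on each surface of Euler characteristic at least $-3$. For instance, on the Klein bottle, Conjecture~\ref{conj:petersen} for all $r$ follows from Tutte's conjecture on that surface. Likewise, by the proof of Corollary~\ref{cor:exact}, Tutte's conjecture for apex graphs would give $\chi'=\lceil\chi'_f\rceil$ for all planar multigraphs.

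\item[3.] The short cycle in Lemma~\ref{lem:key} serves to provide four exchangeable colours, and three colours do not suffice. The Petersen graph has no removable $T$-join, yet it packs once two copies of any edge are added. Rizzi~\cite{R99} constructed $r$-graphs with no removable $T$-join for every $r\geq3$, so the hypothesis on $G^Z$ cannot be omitted either.

\item[4.] Guenin~\cite{Gu2} proposed an extension of Conjecture~\ref{conj:PC} to signed graphs with no odd-$K_5$-minor. It would be interesting to know whether an analogue of Lemma~\ref{lem:key} for cuts reduces his conjecture to its $4$-colouring case.
\end{itemize}

\end{document}
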